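\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{setup}{Setup (M)}
\theoremstyle{definition}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand\BZ{\mathbb{Z}}
\newcommand\BQ{\mathbb{Q}}
\newcommand\BR{\mathbb{R}}
\newcommand\BD{\mathbb{D}}
\newcommand\BH{\mathbb{H}}
\newcommand\CC{\mathcal{C}}
\newcommand\CL{\mathcal{L}}
\newcommand\CM{\mathcal{M}}
\newcommand\CN{\mathcal{N}}
\newcommand\CO{\mathcal{O}}
\newcommand\CX{\mathcal{X}}
\newcommand\om{\omega}
\newcommand\vep{\varepsilon}
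\newcommand\vph{\varphi}
\newcommand\pl{\partial}
\newcommand\db{\bar{\partial}}
\newcommand\dd{\mathrm{d}}
\newcommand\dc{\mathrm{d}^{\mathrm{c}}}
\newcommand\ddc{\mathrm{dd}^{\mathrm{c}}}
\newcommand\w{\wedge}
\newcommand\reg{\mathrm{reg}}
\newcommand\sing{\mathrm{sing}}
\newcommand\loc{\mathrm{loc}}
\newcommand\IC{\mathrm{IC}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Singular limits of Moishezon varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar conjectured that a proper family of Moishezon varieties over a punctured disk stays Moishezon across the puncture in two situations: when the components of the central fibre are Moishezon, and when the central fibre is irreducible with rational singularities.
We prove both statements.
The total space is not assumed to be K\"ahler.
\end{abstract}

\maketitle

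\tableofcontents

\section*{Introduction}
A compact complex variety is \textit{Moishezon} if it is bimeromorphic to a projective one.
A proper morphism is \textit{Moishezon} if it is bimeromorphic, over its base, to a projective morphism.
Hironaka \cite{Hir62} showed that a smooth limit of projective manifolds can fail to be K\"ahler, so the Moishezon property is the form of algebraicity that one can hope to keep in a limit.
To keep it, one has to stop the divisors of nearby fibres from acquiring infinite volume.
On a K\"ahler total space these volumes are cohomological.
In general, the natural way to measure them is a \textit{Gauduchon metric}, that is, a hermitian metric $\om_G$ with $\ddc\om_G^{n-1}=0$ \cite{Gau77}.
The volume of a divisor then depends only on its Bott--Chern class.

\smallskip

For smooth families, this idea has a long history.
Popovici \cite{Pop13} proved that a limit of projective manifolds is Moishezon if the Hodge number $h^{0,1}$ does not jump, or if the limit is strongly Gauduchon.
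Barlet \cite{Bar15} and Rao--Tsai \cite{RT21,RT22} extended these results to Moishezon fibres and studied when the family itself is Moishezon.
The general smooth case is the subject of \cite{Pop19}, whose approach is to build a strongly Gauduchon metric on the limit.

\smallskip

The limits which occur in moduli theory and in geometric transitions are singular.
Pan \cite{Pan22} showed that Gauduchon metrics stay uniformly bounded when smooth fibres degenerate to an irreducible variety, and he later constructed such metrics on every compact variety \cite{Pan25}.
This controls the metrics, but not the classes which they measure.
A class can have infinite monodromy, and its Bott--Chern representatives can blow up.
In fact, rational surfaces degenerate to irreducible normal surfaces without any non-constant meromorphic function (see Section~\ref{subsec:example}).
One is led to the following problem.

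\begin{ques}
For which central fibres is a degeneration of Moishezon varieties a Moishezon morphism?
\end{ques}

Koll\'ar \cite[\S1]{Kol22} conjectured two answers.
It should be enough that the irreducible components of the central fibre are Moishezon.
It should also be enough that the central fibre is irreducible with rational singularities.
We work in a setting which covers both.

\begin{setup}
Let $\CX$ be a normal irreducible complex space of dimension $n+1\geq2$.
Let $\pi:\CX\to\BD$ be a proper surjective holomorphic map with connected fibres $X_t$.
Assume that one of the following conditions holds:
\begin{itemize}
\item[(C)] every irreducible component of $X_0$ belongs to Fujiki's class $\CC$;
\item[(R)] the fibre $X_0$ is reduced, irreducible, and has rational singularities.
\end{itemize}
\end{setup}

\begin{bigthm}\label{bigthm:A}
In Setup~(M), suppose that $X_t$ is Moishezon for every $t\neq0$.
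Then $\pi$ is Moishezon over a neighbourhood of $0$.
In particular, all components of $X_0$ are Moishezon.
\end{bigthm}

Under (C), normality and connectedness are no restriction, by normalization and Stein factorization.
Since the fibres of a Moishezon morphism are Moishezon \cite{Kol22}, we obtain a characterization:
\textit{a proper map from an irreducible space onto a disk is locally Moishezon if and only if the components of its fibres are Moishezon.}
Under (R), nothing is assumed on the global geometry of $X_0$.
For instance, a variety with log terminal singularities which is not Moishezon has no smoothing with projective fibres.
As far as we know, both statements were open for singular central fibres.
The smooth case is included, and our proof does not use the results on it quoted above.

\smallskip

The same arguments bound the masses of positive currents in transcendental classes.
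A \textit{flat class} is a possibly multivalued flat section of $R^2\pi_*\BR$ over the punctured disk $\BD^*$.

\begin{bigthm}\label{bigthm:B}
In Setup~(M), suppose that $\pi$ is smooth over $\BD^*$, with fibres in class $\CC$.
Let $\om$ be a hermitian metric on $\CX$, and let $c$ be a flat class which is pseudoeffective on every fibre.
Then:
\begin{enumerate}
\item the orbit of $c$ under monodromy is finite;
\item there is $C>0$ such that $\int_{X_t}T\w\om^{n-1}\leq C$ for all small $t\neq0$ and all closed positive $(1,1)$-currents $T$ on $X_t$ in the class $c$.
\end{enumerate}
\end{bigthm}

The two cases rest on different uses of positivity.
Under (R), every class extends topologically after a base change.
The remaining obstruction is a torsion section of $R^2\pi_*\CO$, which gives the $(1,1)$-representatives of the class a pole of some order $k$.
The leading term of this pole has opposite signs on the two rays $t^k>0$ and $t^k<0$.
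The class is pseudoeffective on both rays, and this forces the leading term to vanish.

Under (C) there is no torsion, but the class may have residues along the central fibre.
We represent it by a form whose leading singular terms vanish on the annuli joining adjacent components.
The maximum principle on these annuli then reduces the mass bound to an inequality on the dual graph.

\smallskip

Section~\ref{sec:prelim} collects standard facts.
Sections~\ref{sec:R} and~\ref{sec:C} treat the conditions (R) and (C), and are independent of each other.
Both theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
We put $\dc=\frac{i}{2}(\db-\pl)$, so that $\ddc=i\pl\db$.
Smooth forms on a singular space are restrictions of smooth forms under local embeddings.
The disk $\BD$ will be shrunk without further notice.

\subsection{Pseudoeffective classes}
A compact variety is in class $\CC$ if it is bimeromorphic to a compact K\"ahler manifold.
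This class is stable under passing to subvarieties, and it contains every variety which is projective over one of its members \cite{Fuj78}.
The same holds for Moishezon varieties.

A manifold $X$ in class $\CC$ satisfies the $\ddc$-lemma and has a Hodge decomposition \cite{DGMS75}.
A class in $H^2(X,\BR)$ is \textit{pseudoeffective} if it contains a closed positive $(1,1)$-current $T$.
If $\theta$ is a smooth closed real $(1,1)$-form in the same class, then $T=\theta+\ddc\vph$ for a quasi-plurisubharmonic (quasi-psh) function $\vph$.
The pseudoeffective cone is closed and contains no line.
Bigness of a line bundle on $X$ depends only on its real Chern class.

\subsection{Models}
A \textit{model} of $\pi$ is a resolution $Y$, by a projective morphism, of the pull-back of $\CX$ under a base change $t\mapsto t^d$.
We keep the notation $\pi:Y\to\BD$, and we set $Y^*=Y\setminus Y_0$.
We may assume that $Y^*\to\BD^*$ is smooth and that $Y$ retracts onto $Y_0$.

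Suppose that the fibres $Y_t$, $t\neq0$, are in class $\CC$.
Their Hodge numbers are then constant, so $R^2\pi_*\CO_Y$ is locally free over $\BD^*$ and commutes with base change there.
As $\BD$ and $\BD^*$ are Stein, we have
\begin{equation}\label{eq:leray}
H^2(Y,\CO)=\Gamma(\BD,R^2\pi_*\CO_Y),\qquad
H^2(Y^*,\CO)=\Gamma(\BD^*,R^2\pi_*\CO_Y).
\end{equation}

The next lemma is the usual Baire argument (cf.\ \cite{Pop13,RT21}).

\begin{lem}\label{lem:bigclass}
If $Y_t$ is Moishezon for all $t\neq0$, there is an integral flat class $c$ such that each determination of $c$ on each fibre is the class of a big effective divisor.
\end{lem}

\begin{proof}
Pull $Y^*$ back to the universal cover $\BH$ of $\BD^*$, and call the resulting family $\widetilde Y$.
The group $H^2(\widetilde Y,\BZ)$ is countable.
So one of its elements $c$ is the class of a big line bundle on uncountably many fibres.
The image of $c$ in $H^2(\widetilde Y,\CO)$ is a holomorphic section of a vector bundle on $\BH$ with uncountably many zeros, hence it vanishes.
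Thus $c=c_1(L)$ for a line bundle $L$ on $\widetilde Y$.

Outside a countable subset of $\BH$, all the functions $\tau\mapsto h^0(L_\tau^m)$ take their minimal value.
Since $L_\tau$ is big at some point outside this subset, it is big everywhere, and one power $L^m$ has sections on every fibre.
We replace $c$ by $mc$.
\end{proof}

\begin{lem}\label{lem:criterion}
If some model carries a line bundle which is big on its fibres over $\BD^*$, then $\pi:\CX\to\BD$ is Moishezon near $0$.
\end{lem}

\begin{proof}
The direct images of the powers of the line bundle are coherent.
So global sections of a high power embed a very general fibre bimeromorphically, and $Y$ is Moishezon over $\BD$.
The Moishezon property descends under the generically finite map $Y\to\CX$, because meromorphic functions on $Y$ are algebraic over those of $\CX$.
\end{proof}

\subsection{Hartogs' lemma in families}\label{subsec:hartogs}
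Let $X^\circ$ be a connected open subset of a central fibre along which the family is smooth, and let $t_j\to0$.
Let $u_j$ be functions on the fibres over $t_j$.
Assume that, near each compact subset of $X^\circ$, they are uniformly bounded from above and $\ddc u_j$ is uniformly bounded from below.
Applying Hartogs' lemma in local product charts gives an alternative.
Either $u_j\to-\infty$ locally uniformly along $X^\circ$, or a subsequence converges in $L^1_\loc$ to a quasi-psh function on $X^\circ$.

\subsection{Example}\label{subsec:example}
A hyperbolic Inoue surface contains two cycles of rational curves.
Contracting one of them gives a normal surface $X_0$ with a cusp singularity.
Looijenga \cite{Loo81} showed that every smoothing of the cusp extends to $X_0$, and that the smooth fibres are rational surfaces.
The surface $X_0$ is irreducible and log canonical, but it has algebraic dimension zero.
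So Theorem~\ref{bigthm:A} fails if rational singularities are replaced by log canonical ones.

\section{Central fibres with rational singularities}\label{sec:R}
In this section we assume (R).
By Elkik's theorem \cite{Elk78}, the total space has rational singularities near $X_0$.
This remains true after any base change, since the central fibre does not change.
We denote by $\mu:Y\to\CX$ a projective resolution which is an isomorphism over $\CX^\reg$.
Note that $X_0^\reg\subset\CX^\reg$.
We have $R^q\mu_*\CO_Y=0$ for $q>0$, and the exponential sequence gives $R^1\mu_*\BQ=0$.

\subsection{Extension of topological classes}
The following statement is local over $\CX$, so it needs no K\"ahler assumption.
For related results on projective families, see \cite{KL21}.

\begin{prop}\label{prop:top}
After a base change, the restriction map $H^2(Y,\BQ)\to H^2(Y_t,\BQ)$ is surjective.
\end{prop}

\begin{proof}
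Let $\Psi$ and $\Phi$ be the nearby and vanishing cycle functors of $\pi:\CX\to\BD$.
They fit into triangles $K|_{X_0}\to\Psi K\to\Phi K$, and $\Psi[-1]$, $\Phi[-1]$ preserve perversity.
Put $F=R\mu_*\BQ_Y$.
The complex $\Psi F$ depends only on $Y^*$, and $X_0$ is compact.
By the monodromy theorem, we may therefore assume after a base change that the monodromy of $\Psi F$ is unipotent.
Let $N$ be its logarithm.

Since $\mu$ is projective, Saito's decomposition theorem \cite{Sai88} applies.
It writes $F$ as a direct sum of complexes $K=\IC_S(\CL)[-d-s]$.
Here $S$ is an irreducible subvariety of dimension $s$, and $\CL$ is a polarizable variation of Hodge structure on a Zariski open subset of $S$.
The integer $d$ is the degree in which $\CL$ appears in $K$.
Let $F'$ be the sum of the terms with $S\not\subset X_0$.
Then $\Psi F'=\Psi F$, and $H^2(X_0,F')$ is a summand of $H^2(Y_0,\BQ)=H^2(Y,\BQ)$.
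It thus suffices to prove that, for each term $K$ of $F'$,
\begin{equation}\label{eq:vanishing}
\text{the cohomology sheaves of $\Phi K$ vanish in degrees $\leq2$.}
\end{equation}

An intersection complex has no subobject or quotient supported in $X_0$.
So, in the perverse category, $\mathrm{can}:\Psi K\to\Phi K$ is surjective and $\mathrm{var}:\Phi K\to\Psi K$ is injective.
Hence $\Phi K$ is the image of $N$.
Moreover, if its support has dimension $e\leq s-1$, perversity shows that $\Phi K$ lies in degrees $\geq d+s-1-e$.

\smallskip

\noindent{\bf Case 1. $S\neq\CX$.}
We have $d\geq2$, because $\mu_*\BQ=\BQ$ and $R^1\mu_*\BQ=0$.
If $d\geq3$, we are done.
If $d=2$, then $\CL$ is generically a summand of $R^2\mu_*\BQ$.
This sheaf is spanned by Chern classes, since $R^2\mu_*\CO_Y=0$.
So $\CL$ is a polarizable variation of type $(1,1)$, and its monodromy is finite.
Therefore $N=0$ at the general points of $S\cap X_0$.
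This gives $e\leq s-2$, and \eqref{eq:vanishing} follows.

\smallskip

\noindent{\bf Case 2. $S=\CX$.}
Here $d=0$, $s=n+1$, and $\Phi K$ is supported in $X_0^\sing$, which has dimension at most $n-2$.
We need $e\leq n-3$.
So we must show that $\Phi K$ vanishes at a general point $x$ of an $(n-2)$-dimensional component of $X_0^\sing$.
A general transversal slice reduces this to a one-parameter deformation of a rational surface singularity.
Let $M$ be its Milnor fibre.

By the properties of $\mathrm{can}$ and $\mathrm{var}$, the stalk of $\Phi K$ at $x$ is the image of the variation map $IH^2(M)\to IH^2_c(M)$.
The link of a rational surface singularity is a rational homology sphere, so $IH^2_c(M)\to IH^2(M)$ is bijective.
It remains to see that $N=0$ on $IH^2(M)$.

This space is a summand of $H^2(\widetilde M,\BQ)$, where $\widetilde M$ is the minimal resolution of $M$.
The intersection form of $\widetilde M$ is negative definite.
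Indeed, if $M$ is smooth, this is the formula $\mu_0+\mu_+=2p_g=0$ of \cite{Ste83}.
In general, openness of versality allows us to smooth the singular points of $M$ along their Artin components \cite{Art74}.
This identifies $\widetilde M$ with the Milnor fibre of a smoothing.
Finally, a unipotent isometry of a definite form is the identity.
\end{proof}

\subsection{Compactness of potentials}
Fix a hermitian metric $\om$ on $\CX$.
The next lemma is a form of the sup-$L^1$ comparison in families, which was conjectured in \cite{DGG23} and studied in \cite{Ou22}.
We prove the version that we need.

\begin{lem}\label{lem:compact}
Let $t_j\to0$.
Let $u_j$ be quasi-psh functions on $Y_{t_j}$ with $\ddc u_j\geq-C\mu^*\om$ and $\sup u_j=0$.
Then a subsequence converges in $L^1_\loc$ along $X_0^\reg$ to a quasi-psh function $u\leq0$.
\end{lem}

\begin{proof}
Otherwise $u_j\to-\infty$ locally uniformly along the connected set $X_0^\reg$.
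Let $y_j$ be a maximum point of $u_j$.
We may assume that $\mu(y_j)\to x\in X_0$.
Choose a neighbourhood $U$ of $x$ with a finite map $(p,\pi):U\to B\times\BD$, where $B\subset\mathbb C^n$ is a ball centred at $p(x)=0$.
Choose also a bounded function $\rho$ on $U$ with $\ddc\rho\geq C\om$.
The functions
\[
v_j(z)=\max\{u_j(y)+\rho(\mu(y)) \mid y\in Y_{t_j}\cap\mu^{-1}(U),\ p(\mu(y))=z\}
\]
are psh on $B$.
They are uniformly bounded from below at the points $z_j=p(\mu(y_j))$, which tend to $0$.

Take a small linear disk centred at $0$ whose boundary avoids the proper analytic subset $p(X_0^\sing\cap U)$.
On the boundary of its translate by $z_j$, the function $v_j$ tends uniformly to $-\infty$.
This contradicts the maximum principle.
\end{proof}

\subsection{Removing the pole}

\begin{thm}\label{thm:R}
Assume (R), and that $Y_t$ is in class $\CC$ for $t\neq0$.
If $c\in H^2(Y,\BR)$ is pseudoeffective on every fibre $Y_t$, $t\neq0$, then its image in $H^2(Y,\CO)$ is zero.
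\end{thm}

\begin{proof}
Let $\gamma\in H^2(Y,\CO)=H^2(\CX,\CO)$ be the image of $c$.
By \eqref{eq:leray}, it is a section of a coherent sheaf on $\BD$ which vanishes on $\BD^*$.
Suppose that $\gamma\neq0$, and let $k\geq1$ be minimal with $t^k\gamma=0$.

Represent $\gamma$ by a \v Cech cocycle $(\gamma_{abc})$ on a Stein cover $(U_a)$ of $\CX$.
Then $t^k\gamma_{abc}=(\delta f)_{abc}$ for a holomorphic cochain $f=(f_{ab})$, whose restriction to $X_0$ is a cocycle.
In the exact sequence
\begin{equation}\label{eq:connecting}
H^1(\CX,\CO)\longrightarrow H^1(X_0,\CO)\longrightarrow H^2(\CX,\CO)
\end{equation}
given by multiplication by $t$, the class $[f|_{X_0}]$ maps to $t^{k-1}\gamma\neq0$.
We will get a contradiction by lifting this class to $\CX$.

\smallskip

\noindent{\bf Step 1. A representative with a pole.}
Let $(\rho_a)$ be a partition of unity, and set
\[
\xi=\sum f_{ab}\,\rho_a\,\db\rho_b,\qquad
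\gamma'=\sum\gamma_{abc}\,\rho_a\,\db\rho_b\w\db\rho_c .
\]
These are smooth forms on $\CX$ with $\db\xi=t^k\gamma'$.
On $X_0\cap U_a$ we have
\[
\xi=\db w_a,\qquad\text{where}\quad w_a=\sum_b\rho_bf_{ab}\quad\text{and}\quad w_a-w_b=f_{ab}.
\]
We fix the sign in the Dolbeault isomorphism so that $\gamma'$ represents $\gamma$.
Then $c$ has a smooth closed real representative $\alpha$ on $Y$ with $\alpha^{0,2}=\mu^*\gamma'$.
The form $\alpha-2\re\dd(t^{-k}\xi)$ on $Y^*$ is closed and of type $(1,1)$.
Its restriction to a fibre is
\[
\theta_t=\bigl(\alpha^{1,1}-2\re(t^{-k}\pl\xi)\bigr)\big|_{Y_t}.
\]
By assumption, there are quasi-psh functions $\vph_t$ on $Y_t$ with $|t|^k\theta_t+\ddc\vph_t\geq0$.

\smallskip

\noindent{\bf Step 2. Limits along two rays.}
As $\mu$ is projective, there is a quasi-psh function $\chi$ on $Y$, smooth over $\CX^\reg$, with $\alpha^{1,1}\leq C\mu^*\om+\ddc\chi$.
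Therefore $u_t=\vph_t+|t|^k\chi$ satisfies $\ddc u_t\geq-C'\mu^*\om$ on $Y_t$.
Normalize it by $\sup u_t=0$.

We apply Lemma~\ref{lem:compact} along a ray on which $t^k=|t|^k$, and along a ray on which $t^k=-|t|^k$.
Along $X_0^\reg$, the terms $|t|^k\alpha$ and $|t|^k\chi$ tend smoothly to zero.
Moreover $\re\pl\xi=\ddc\im w_a$ on $X_0\cap U_a$.
We obtain two quasi-psh functions $u_+,u_-\leq0$ on $X_0^\reg$ such that
\begin{equation}\label{eq:tworays}
\ddc(u_+-2\im w_a)\geq0,\qquad \ddc(u_-+2\im w_a)\geq0 .
\end{equation}
The sum $u_++u_-$ is psh and bounded from above on $X_0^\reg$.
It extends to a resolution of $X_0$, so it is constant.
Hence $u_+$ is bounded, and both inequalities in \eqref{eq:tworays} are equalities.

\smallskip

\noindent{\bf Step 3. Conclusion.}
The functions $h_a=\im w_a-u_+/2$ are locally bounded on $U_a\cap X_0$ and pluriharmonic on its regular part.
They satisfy $h_a-h_b=\im f_{ab}$.

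Each $h_a$ is locally the imaginary part of a holomorphic function on $X_0$.
Indeed, it extends pluriharmonically to a resolution $\nu$ of $X_0$.
There it has a conjugate near each fibre of $\nu$, because $R^1\nu_*\BR=0$.
The resulting holomorphic function descends by normality.

Thus $[f|_{X_0}]$ vanishes in $H^1(X_0,\CO/\BR)$, so it comes from $H^1(X_0,\BR)=H^1(\CX,\BR)$.
In particular it lifts to $H^1(\CX,\CO)$.
By \eqref{eq:connecting} we get $t^{k-1}\gamma=0$, a contradiction.
\end{proof}

\section{Central fibres with components in class \texorpdfstring{$\CC$}{C}}\label{sec:C}
In this section we assume (C).
By semistable reduction \cite{KKMS73}, there is a model $Y$ whose central fibre $Y_0=\sum Y_i$ is a reduced divisor with simple normal crossings.
All the strata of $Y_0$ are projective over subvarieties of $X_0$, so they are in class $\CC$.
We write $Y_i^\circ=Y_i\setminus\bigcup_{k\neq i}Y_k$, and we fix a hermitian metric $h$ on $Y$.

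\begin{thm}\label{thm:C}
Assume (C), and that $Y_t$ is in class $\CC$ for $t\neq0$.
Let $c$ be a flat class which is pseudoeffective on every fibre.
Then $c$ is invariant under the monodromy of $Y^*\to\BD^*$.
Moreover, there is $C>0$ such that
\[
\int_{Y_t}T\w h^{n-1}\leq C
\]
for all small $t\neq0$ and all closed positive $(1,1)$-currents $T$ on $Y_t$ in the class $c$.
\end{thm}

\subsection{Monodromy}
We use Steenbrink's limit mixed Hodge structure \cite{Ste76}, \cite[\S11.2]{PS08}.
Its construction only requires the Hodge decomposition on the strata of $Y_0$, so it applies here.
We need three facts:
\begin{itemize}
\item the sheaves $R^q\pi_*\CO_Y$ are locally free on $\BD$ and commute with base change;
\item the monodromy is $e^N$ with $N$ nilpotent, and $N$ lowers by $2$ the weights of $H^2$, which lie between $0$ and $4$;
\item the Hodge subspace $F^1H^2$ of the limit is the kernel of the natural map to $H^2(Y_0,\CO)$.
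\end{itemize}

The classes $e^{kN}c$, $k\in\BZ$, are pseudoeffective on every fibre.
In particular they are of type $(1,1)$, and so is their linear combination $N^2c$.
This last class is invariant.
It defines a section of the locally free sheaf $R^2\pi_*\CO_Y$ which vanishes on $\BD^*$, hence also at $0$.
So $N^2c\in F^1\cap W_0=0$.
Now $c+kNc$ is pseudoeffective for all $k\in\BZ$.
Letting $k\to\pm\infty$ shows that $Nc$ and $-Nc$ are both pseudoeffective, so $Nc=0$.

By the Wang sequence, $c$ extends to a class in $H^2(Y^*,\BR)$.
By \eqref{eq:leray}, its image in $H^2(Y^*,\CO)$ is zero.
So it is represented by a smooth closed real $(1,1)$-form $\theta^0$ on $Y^*$.
At this stage we have no control on the growth of $\theta^0$.

\subsection{A representative with logarithmic growth}
An \textit{adapted chart} is a polydisk $U\subset Y$ with coordinates $(z_1,\dots,z_r,y)$ such that $t=z_1\cdots z_r$.
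We index the components meeting $U$ so that $Y_k\cap U=\{z_k=0\}$, and we put $U^*=U\setminus Y_0$.
Consider the closed real $(1,1)$-forms
\[
\eta_{jk}=\re\Bigl(\frac{\dd z_j}{z_j}\w\frac{\dd\bar z_k}{\bar z_k}\Bigr)
=\dd\log|z_j|\w\dd\log|z_k|+\dd\arg z_j\w\dd\arg z_k .
\]
Up to a constant, they are the curvature forms of Deligne's symbols \cite{Del91}.
The $\eta_{jk}$ with $j<k$ form a basis of $H^2(U^*,\BR)$, and $\eta_{jj}=0$.

Let $\CM$ be the sheaf on $Y$ of functions $g_0+\sum_kg_k\log|z_k|^2$, where the $g_k$ are smooth and real.
Let $\CN$ be the sheaf of forms
\begin{equation}\label{eq:N}
\sum_{j<k}n_{jk}\,\eta_{jk}+\ddc\Bigl(g_0+\sum_kg_k\log|z_k|^2\Bigr),\qquad n_{jk}\in\BR .
\end{equation}
Neither sheaf depends on the coordinates.
For $\CN$, this follows from the identities
\[
\re\Bigl(\dd f\w\frac{\dd\bar z_k}{\bar z_k}\Bigr)=\ddc\bigl(\im f\cdot\log|z_k|^2\bigr),\qquad
\re(\dd f\w\dd\bar g)=\ddc\im(f\bar g),
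\]
which hold for holomorphic functions $f$ and $g$.

\begin{prop}\label{prop:theta}
There is a global section $\theta$ of $\CN$ whose restriction to each $Y_t$ represents $c$, and whose local expressions \eqref{eq:N} satisfy
\begin{equation}\label{eq:flat}
\ddc g_k|_{Y_k}=0\qquad\text{for } 1\leq k\leq r .
\end{equation}
\end{prop}

\begin{proof}
We divide the proof into two steps.

\smallskip

\noindent{\bf Step 1. A section of $\CN$.}
Let $j:Y^*\to Y$ be the inclusion.
Consider the sheaf of smooth real functions $w$ on $U^*$ such that $\theta^0+\ddc w\in\CN$, taken modulo $\CM$.
It has local sections, because $U^*$ is Stein and the $\eta_{jk}$ span its cohomology.

Let $w,w'$ be two such functions.
The form $\ddc(w-w')$ is exact on $U^*$, so all its coefficients $n_{jk}$ vanish.
Hence $w-w'$ is pluriharmonic on $U^*$ modulo $\CM$.
This means that $w-w'\in\re F+\CM$ for some $F\in\CO(U^*)$.
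Furthermore, $\re F\in\CM$ if and only if $F$ extends holomorphically to $U$.
Indeed, if $\re F$ has logarithmic growth, then $e^F$ is a monomial times a unit, and the monomial is trivial since $F$ is single-valued.

Our sheaf is therefore a torsor under $j_*\CO/\CO$.
As $j$ is a Stein map, we have an exact sequence
\[
H^1(Y^*,\CO)\longrightarrow H^1(Y,j_*\CO/\CO)\longrightarrow H^2(Y,\CO)\longrightarrow H^2(Y^*,\CO).
\]
The last map is injective by \eqref{eq:leray}, since $R^2\pi_*\CO_Y$ is locally free.
So the class of the torsor comes from a holomorphic cocycle $(F_{ab})$ on $Y^*$.

Write $F_{ab}=F_a-F_b$ with $F_a$ smooth.
The forms $\db F_a$ glue to a form $\xi$ on $Y^*$, and the forms $\ddc\re F_a$ glue to the exact form $\re(i\,\dd\xi)$.
Adding this form to $\theta^0$, with the appropriate sign, makes the torsor trivial and does not change the class $c$.
Since $\CM$ is a module over smooth functions, a partition of unity then gives a global function $w$ such that $\theta=\theta^0+\ddc w$ is a section of $\CN$.

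\smallskip

\noindent{\bf Step 2. Normalization.}
Fix $i$, and let $R$ be the real vector field generating the dilations $z_i\mapsto e^sz_i$.
Restrict $\theta$ and $\iota_R\theta$ to the hypersurface $\{z_i=\vep\}$, and let $\vep\to0$.
By \eqref{eq:N}, locally uniformly on $Y_i^\circ$,
\[
\frac{\theta}{\log|\vep|^2}\longrightarrow\kappa_i:=\ddc g_i|_{Y_i},\qquad
\iota_R\theta\longrightarrow\lambda_i:=2\dc g_i|_{Y_i}+\sum_{k\neq i}\nu_k\,\dd\log|z_k| ,
\]
where the $\nu_k$ are constants.

These limits do not depend on the chart.
Indeed, a change of chart modifies $R$ by $O(|z_i|)$ in a logarithmic frame.
In such a frame the coefficients of $\theta$ are $O(|\log|z_i||)$, and $\theta(R,JR)$ tends to $0$.

So $\kappa_i$ is a smooth form on $Y_i$, and $\lambda_i$ is an integrable form on $Y_i$.
They satisfy $\dd\lambda_i=2\kappa_i$ in the sense of currents.
By the $\ddc$-lemma on $Y_i$, we have $\kappa_i=\ddc v_i$ with $v_i$ smooth.
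Extend $v_i$ smoothly to $Y$, and let $\sigma_i$ be the canonical section of $\CO(Y_i)$, endowed with a smooth metric.
Replacing $\theta$ by $\theta-\ddc\sum_iv_i\log|\sigma_i|^2$ gives \eqref{eq:flat}.
\end{proof}

Cover $Y_0$ by the interiors of finitely many closed unit polydisks, each contained in a larger adapted chart.
In such a polydisk, let $\Omega_i\subset Y_t$ be the region where $|z_i|\leq|z_k|$ for all $k\leq r$.
We use $((z_k)_{k\neq i},y)$ as coordinates on $\Omega_i$.
Since $|\pl z_i/\pl z_k|=|z_i/z_k|\leq1$, the metric $h$ is uniformly equivalent to the euclidean metric in these coordinates.

By a \textit{neck} we mean an annulus in $Y_t$ obtained by fixing all the coordinates except two of them, $z_i$ and $z_j$.
The product $z_iz_j$ is then constant.

\begin{lem}\label{lem:theta}
There is a constant $C$, independent of $t$, such that:
\begin{enumerate}
\item on $\Omega_i$, the coefficients of $\theta|_{Y_t}$ are bounded by $C\prod_{k\neq i}|z_k|^{-1}$;
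\item on every neck, $\theta\leq\ddc P$, where $P=C\sum_{k\leq r}|z_k|^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We expand \eqref{eq:N} using
\[
\ddc(g_k\log|z_k|^2)=\log|z_k|^2\,\ddc g_k+\dd g_k\w\dc\log|z_k|^2+\dd\log|z_k|^2\w\dc g_k .
\]

(i) On $Y_t$ we have $\dd z_i/z_i=-\sum_{k\neq i}\dd z_k/z_k$.
As $\eta_{kk}=0$, no double pole appears.
So the bound is clear for all terms except $\log|z_i|^2\,\ddc g_i$.
By \eqref{eq:flat}, the coefficients of $\ddc g_i|_{Y_t}$ are $O\bigl(|z_i|(1+\sum_{k\neq i}|z_k|^{-1})\bigr)$.
The factor $|z_i|$ absorbs the logarithm.

(ii) We evaluate on $(\zeta,\bar\zeta)$, where $\zeta=z_j\pl_j-z_i\pl_i$ is tangent to the neck.
Put $\varrho=|z_i|+|z_j|$.
On the neck, each $\dd z_k/z_k$ is a real multiple of $\dd z_j/z_j$.
Hence all the forms $\eta_{kl}$ vanish there.
The terms without a factor $\log|z_k|^2$ are $O(\varrho)$.
By \eqref{eq:flat}, we have $\ddc g_k(\zeta,\bar\zeta)=O(|z_k|\varrho^2)$ if $k\neq i,j$, and $\ddc g_k(\zeta,\bar\zeta)=O(|z_k|)$ if $k\in\{i,j\}$.
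Altogether,
\[
|\theta(\zeta,\bar\zeta)|\leq C'\bigl(|z_i|^{1/2}+|z_j|^{1/2}\bigr).
\]
We conclude since $\pl\db|z_k|^{1/2}(\zeta,\bar\zeta)=|z_k|^{1/2}/16$ for $k\in\{i,j\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
It remains to prove the mass bound.
It is enough to show that any sequence of currents $T$ in the class $c$, on fibres $Y_t$ with $t\to0$, has a subsequence of bounded mass.
We omit the index of the sequence, and we write $T=\theta|_{Y_t}+\ddc\vph$.

Choose the metrics on the bundles $\CO(Y_i)$ so that $\prod_i|\sigma_i|=|t|$.
The curvature forms $\Theta_i$, given by $-\ddc\log|\sigma_i|^2$ on $Y^*$, then satisfy $\sum_i\Theta_i=0$.
Fix $\delta>0$, and put
\[
K_i=\{x\in Y_t\mid|\sigma_k(x)|\geq\delta\text{ for all }k\neq i\}.
\]
For $\delta$ small, $K_i$ contains the set $\{|z_k|=1\text{ for all }k\neq i\}\cap Y_t$ in each of our polydisks which meets $Y_i$.
As $t\to0$, it accumulates on a compact subset of $Y_i^\circ$.
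Define
\[
b_i=\frac{\sup_{K_i}\vph}{-\log|t|^2},\qquad
m=1+\max_{i,k}|b_i-b_k|,\qquad
\psi=\vph+\sum_ib_i\log|\sigma_i|^2 .
\]
Similar weights occur in the study of psh metrics on degenerations, cf.\ \cite{BFJ16}.
We have
\begin{equation}\label{eq:T}
T=\Bigl(\theta+\sum_ib_i\Theta_i\Bigr)\Big|_{Y_t}+\ddc\psi,
\end{equation}
and the form $\sum_ib_i\Theta_i$ is $O(m)$.
On $K_i$ we can write
\[
\psi=\vph-\sup_{K_i}\vph+\sum_{k\neq i}(b_k-b_i)\log|\sigma_k|^2 .
\]
Therefore
\begin{equation}\label{eq:sup}
\Bigl|\sup_{K_i}\psi\Bigr|\leq Cm\qquad\text{for every } i .
\end{equation}

\smallskip

\noindent{\bf Step 1. Upper bound.}
In one of our polydisks, set
\[
v=\vph+\sum_{k\leq r}b_k\log|z_k|^2+P .
\]
Since $\prod_i|\sigma_i|=|z_1\cdots z_r|$, we have $v=\psi+O(m)$.
By Lemma~\ref{lem:theta}~(ii), $v$ is subharmonic (or $-\infty$) on every neck.

Take a point where two coordinates $z_i,z_j$ have modulus less than $1$.
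By the maximum principle, we can move along the corresponding neck, without decreasing $v$, until one of them has modulus $1$.
After at most $r-1$ such moves we reach one of the sets $K_i$.
Hence \eqref{eq:sup} gives
\begin{equation}\label{eq:upper}
\psi\leq Cm\qquad\text{on }Y_t .
\end{equation}

By Lemma~\ref{lem:theta}~(i), the form $\theta|_{Y_t}$ is uniformly bounded near compact subsets of $Y_i^\circ$.
So we can apply Section~\ref{subsec:hartogs}, using \eqref{eq:T}, \eqref{eq:sup} and \eqref{eq:upper}.
After extraction, $\psi/m$ converges in $L^1_\loc$ along each $Y_i^\circ$ to a quasi-psh function $u_i$, which is bounded from above.

\smallskip

\noindent{\bf Step 2. The numbers $m$ are bounded.}
Suppose that $m\to\infty$.
We may assume that $(b_k-\min_lb_l)/m$ converges to a number $B_k$.
These limits are not all equal.
Dividing \eqref{eq:T} by $m$, we obtain
\[
\sum_{k\neq i}(B_k-B_i)\,\Theta_k+\ddc u_i\geq0\qquad\text{on }Y_i^\circ .
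\]
As $u_i$ is bounded from above, this inequality extends to $Y_i$.
Pairing it with a Gauduchon metric $\om_i$ on $Y_i$ gives
\[
\sum_{k\neq i}(B_k-B_i)\int_{Y_i\cap Y_k}\om_i^{n-1}\geq0 .
\]
So if $B_i$ is maximal, then $B_k=B_i$ for every component $Y_k$ which meets $Y_i$.
Since $Y_0$ is connected, all the $B_k$ are equal, a contradiction.

\smallskip

\noindent{\bf Step 3. The $L^1$-estimate.}
We now know that $m$ is bounded.
We claim that $\int_{Y_t}|\psi|\,h^n$ is bounded as well.
It suffices to work on a region $\Omega_i$, with the function $v$ in place of $\psi$.
After subtracting a uniform constant, we may assume that $v\leq0$.

Let $x=(x_k)_{k\neq i}$ satisfy $x_k\geq0$ and $\sum x_k\leq-\log|t|$.
Let $A(x)\leq0$ be the average of $v$ over $y$ and over the torus $\{|z_k|=e^{-x_k},\ k\neq i\}$.
For $x\in[0,1]^{r-1}$, these tori stay near a compact subset of $Y_i^\circ$.
There $v$ is uniformly quasi-psh and bounded in $L^1$, by Step~1.
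So $A\geq-C$ on $[0,1]^{r-1}$.

Subharmonicity on necks shows that $A$ is convex in each variable $x_k$.
A convex function $a\leq0$ satisfies $a(s)\geq s\,a(1)$ for $s\geq1$.
Applying this in each variable in turn, we get
\[
A(x)\geq-C\prod_{k\neq i}\max(1,x_k).
\]
The right-hand side is integrable against $e^{-2\sum x_k}\dd x$.
This proves the claim.

\smallskip

\noindent{\bf Step 4. The mass.}
By \eqref{eq:T} and Stokes' theorem,
\[
\int_{Y_t}T\w h^{n-1}
=\int_{Y_t}\Bigl(\theta+\sum_ib_i\Theta_i\Bigr)\w h^{n-1}
+\int_{Y_t}\psi\,\ddc h^{n-1}.
\]
The first term is bounded by Lemma~\ref{lem:theta}~(i) and Step~2, since $\prod_{k\neq i}|z_k|^{-1}$ is integrable.
The second term is bounded by Step~3.
\qed

\section{Moishezon morphisms and Gauduchon degrees}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{bigthm:A}}
On any model, the fibres over $\BD^*$ are Moishezon manifolds.
Let $c$ be the flat class given by Lemma~\ref{lem:bigclass}.

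\smallskip

\noindent{\bf Case (R).}
Choose the model as in Proposition~\ref{prop:top}.
A positive multiple of $c$ is then the restriction of a class $\tilde c\in H^2(Y,\BZ)$.
By Theorem~\ref{thm:R}, the image of $\tilde c$ in $H^2(Y,\CO)$ vanishes.
So $\tilde c$ is the Chern class of a line bundle on $Y$.
This line bundle is big on the fibres over $\BD^*$, and Lemma~\ref{lem:criterion} applies.

\smallskip

\noindent{\bf Case (C).}
Take a semistable model $Y$.
Choose $t_j\to0$, and effective divisors $D_j\subset Y_{t_j}$ in the class $c$.
By Theorem~\ref{thm:C}, their volumes are bounded.
We use the space of compact $(n-1)$-cycles contained in the fibres of $Y\to\BD$ \cite{Bar75,Fuj78}.
It is a complex space over $\BD$, in which sets of cycles with bounded volume and support in a fixed compact set are relatively compact.
So a subsequence of $(D_j)$ converges to a cycle $D_0\subset Y_0$.

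One of the finitely many local branches $Z$ of the cycle space at $D_0$ contains infinitely many $D_j$.
The function $t$ is not constant on $Z$, and we may assume that $Z\setminus\{t=0\}$ is connected.
Hence all the cycles in $Z\setminus\{t=0\}$ have class $c$, and they are big divisors.

Choose a holomorphic arc in $Z$ through $D_0$ along which $t=s^d$, where $s$ is the parameter and $d\geq1$.
The graph of this family of cycles is a Weil divisor on the pull-back of $Y$ under $s\mapsto s^d$.
On a resolution, its strict transform defines a line bundle which is big on the fibres over $s\neq0$.
We conclude again by Lemma~\ref{lem:criterion}.
\qed

\subsection{Proof of Theorem~\ref{bigthm:B}}
Since $\pi$ is smooth over $\BD^*$, we can choose all models so that $Y_t=X_{t^d}$ for $t\neq0$.
Under (C), both assertions follow from Theorem~\ref{thm:C}, because the pull-back of $\om$ is dominated by a multiple of $h$.

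Assume (R).
By Proposition~\ref{prop:top}, after a base change $c$ extends to $Y$.
This proves (i).
By Theorem~\ref{thm:R}, the extension is represented by a smooth closed real $(1,1)$-form $\theta$ on $Y$.
By Pan's theorem \cite[Theorem~A]{Pan22}, there are a constant $C_G$ and functions $\rho_t$ on the smooth fibres with
\[
\ddc(\rho_t\om^{n-1})=0,\qquad 1\leq\rho_t\leq C_G .
\]
Let $h$ be a hermitian metric on $Y$.
Writing $T=\theta+\ddc\vph$, we get
\[
\int_{Y_t}T\w\om^{n-1}
\leq\int_{Y_t}T\w\rho_t\om^{n-1}
=\int_{Y_t}\theta\w\rho_t\om^{n-1}
\leq C\,C_G\int_{Y_t}h^n .
\]
The volumes of the fibres of $Y\to\BD$ are locally bounded, so (ii) follows.
\qed

\begin{rmk}
Theorem~\ref{bigthm:B} suggests an analogue of Theorem~\ref{bigthm:A} under (R), with ``Moishezon'' replaced by ``class $\CC$''.
We do not prove it here.
For a transcendental class, a further argument is needed to pass from a bound on masses to a K\"ahler current on the singular fibre.
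\end{rmk}

\begin{thebibliography}{KKMS73}

\bibitem[Art74]{Art74} M.~Artin, \textit{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974).

\bibitem[Bar75]{Bar75} D.~Barlet, \textit{Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie}, in Lecture Notes in Math. \textbf{482}, Springer, 1975.

\bibitem[Bar15]{Bar15} D.~Barlet, \textit{Two semi-continuity results for the algebraic dimension of compact complex manifolds}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

\bibitem[BFJ16]{BFJ16} S.~Boucksom, C.~Favre and M.~Jonsson, \textit{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. \textbf{25} (2016).

\bibitem[Del91]{Del91} P.~Deligne, \textit{Le symbole mod\'er\'e}, Publ. Math. IH\'ES \textbf{73} (1991).

\bibitem[DGMS75]{DGMS75} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \textit{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975).

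\bibitem[DGG23]{DGG23} E.~Di~Nezza, V.~Guedj and H.~Guenancia, \textit{Families of K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Elk78]{Elk78} R.~Elkik, \textit{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978).

\bibitem[Fuj78]{Fuj78} A.~Fujiki, \textit{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978).

\bibitem[Gau77]{Gau77} P.~Gauduchon, \textit{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris \textbf{285} (1977).

\bibitem[Hir62]{Hir62} H.~Hironaka, \textit{An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. \textbf{75} (1962).

\bibitem[KKMS73]{KKMS73} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \textit{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

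\bibitem[KL21]{KL21} M.~Kerr and R.~Laza, \textit{Hodge theory of degenerations, (I): consequences of the decomposition theorem}, with an appendix by M.~Saito, Selecta Math. \textbf{27} (2021).

\bibitem[Kol22]{Kol22} J.~Koll\'ar, \textit{Moishezon morphisms}, Pure Appl. Math. Q. \textbf{18} (2022).

\bibitem[Loo81]{Loo81} E.~Looijenga, \textit{Rational surfaces with an anti-canonical cycle}, Ann. of Math. \textbf{114} (1981).

\bibitem[Ou22]{Ou22} W.~Ou, \textit{Admissible metrics on compact K\"ahler varieties}, preprint, 2022.

\bibitem[Pan22]{Pan22} C.-M.~Pan, \textit{Singular Gauduchon metrics}, Compos. Math. \textbf{158} (2022).

\bibitem[Pan25]{Pan25} C.-M.~Pan, \textit{Gauduchon metrics and Hermite--Einstein metrics on non-K\"ahler varieties}, arXiv:2503.02759.

\bibitem[PS08]{PS08} C.~Peters and J.~Steenbrink, \textit{Mixed Hodge structures}, Springer, 2008.

\bibitem[Pop13]{Pop13} D.~Popovici, \textit{Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent. Math. \textbf{194} (2013).

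\bibitem[Pop19]{Pop19} D.~Popovici, \textit{Adiabatic limit and deformations of complex structures}, arXiv:1901.04087.

\bibitem[RT21]{RT21} S.~Rao and I-H.~Tsai, \textit{Deformation limit and bimeromorphic embedding of Moishezon manifolds}, Commun. Contemp. Math. \textbf{23} (2021).

\bibitem[RT22]{RT22} S.~Rao and I-H.~Tsai, \textit{Invariance of plurigenera and Chow-type lemma}, Asian J. Math. \textbf{26} (2022).

\bibitem[Sai88]{Sai88} M.~Saito, \textit{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem[Ste76]{Ste76} J.~Steenbrink, \textit{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976).

\bibitem[Ste83]{Ste83} J.~Steenbrink, \textit{Mixed Hodge structures associated with isolated singularities}, in Proc. Sympos. Pure Math. \textbf{40}, Part~2, Amer. Math. Soc., 1983.

\end{thebibliography}

\end{document}
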